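\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\one}{\mathbf 1}
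\newcommand{\wt}{\widetilde}

\begin{document}

\title{The stable cohomology ring of the real locus of the moduli space of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Let $X_{g,n}$ be the moduli space of real stable curves of genus $g$ with $n$ real marked points, that is, the real locus of the Deligne--Mumford stack $\Mbar_{g,n}$. It is a compact orbifold of dimension $3g-3+n$. In genus $0$ it is a manifold $M_n$ whose topology is well understood. Devadoss \cite{Dev} described its cells, and Davis, Januszkiewicz and Scott \cite{DJS} proved that it is aspherical. Etingof, Henriques, Kamnitzer and Rains \cite{EHKR} computed its rational cohomology ring and its homology operad. Later Rains \cite{Ra} ruled out odd torsion, and Khoroshkin and Willwacher \cite{KW} proved that the ring is Koszul. Other real forms in genus $0$ are studied in \cite{CGZ,KR}.

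In this paper we turn to higher genus, where much less is known. The moduli space of real stable curves is connected \cite{Se}, and the orbifold Euler characteristics of moduli spaces of smooth real curves were computed in \cite{GHJ}. The result closest to ours is Wahl's computation \cite{Wa} of the stable cohomology of non-orientable mapping class groups, which applies to certain components of the locus of smooth curves. To our knowledge, even the first Betti number of $X_{g,n}$ has not been determined for large $g$.

\subsection{The cohomology of $Y_{g,n}$}
On a curve parametrized by $M_n$, every node and every irreducible component is real. Let $Y_{g,n}\subset X_{g,n}$ be the open set defined by this condition. Thus $Y_{0,n}=M_n$, and for $n\ge1$ the complement of $Y_{g,n}$ has codimension at least $2$. Our main result, Theorem \ref{main}, says that
\[
H^*(Y_{g,n},\QQ)=\QQ[\kappa_2,\kappa_4,\kappa_6,\dots]\otimes\Lambda[\epsilon_0,\epsilon_1,\epsilon_2,\dots]
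\]
in all degrees $k$ with $g\ge n+13k+12$. Here $\kappa_{2i}$ has degree $4i$ and is restricted from the complex moduli space. The class $\epsilon_i$ has degree $4i+1$ and is supported on the wall where an oval of the curve shrinks to a point. It has no counterpart in genus $0$ or over $\CC$. The stable Poincar\'e series is therefore
\[
\prod_{i\ge0}\frac{1+t^{4i+1}}{1-t^{4i+4}}=1+t+t^4+2t^5+t^6+2t^8+4t^9+\cdots .
\]

\subsection{The compact space}
All these classes are defined on $X_{g,n}$. In Theorem \ref{compact} we decompose $H^k(X_{g,n},\QQ)$ as a sum over graphs. For fixed $k$ and $n$, every factor in this sum is either an explicit free algebra or one of finitely many cohomology groups coming from curves of bounded genus. It follows that each Betti number of $X_{g,n}$ is eventually a quasi-polynomial in $g$. For large $g$ we find $b_2=0$ and $b_1=1$, except that $b_1=2$ when $n=0$ and $g$ is even. This answers in large genus the question of Morava on $H_1$ that was settled for $M_n$ in \cite{EHKR}.

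We do not compute the groups of bounded genus. They cannot be avoided, since they contain the whole cohomology of the complex moduli spaces $\Mbar_{h,1}$. We also say nothing about torsion.

\subsection{The operad structure}
The homology of the spaces $M_n$ is the operad of $2$-Gerstenhaber algebras \cite{EHKR}, and by gluing it acts on the homology of the spaces $Y_{g,1}$. We show in Corollary \ref{operad} that its ternary bracket acts by zero in the stable range.

\subsection{The analogy with Mumford's conjecture}
Our main theorem is a real counterpart of Mumford's conjecture, proved by Madsen and Weiss \cite{MW}. We use their theorem and Wahl's as inputs. The new difficulty is that $Y_{g,n}$ is glued from many chambers, one for each topological type of real curve, and some of these lie outside the stable range however large $g$ is.

Several ideas in the proof have earlier sources. Spaces of manifolds with Morse singularities are central to \cite{MW}, and the space $W$ of Section \ref{s:W} is a combinatorial space of this kind in dimension one. Steinebrunner \cite{St} found related classes by deleting circles in the one-dimensional bordism category. Push-forwards from boundary strata of $\Mbar_{g,n}(\CC)$ were studied by homotopy theory in \cite{GE,EG}. We detect our odd classes with Kontsevich's space of polygons \cite{Ko}. The passage to the compact space is modelled on Pikaart's work \cite{Pi} over $\CC$.

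\subsection{Organization}
Section 2 states the main theorem, and Section 3 states its consequences for $X_{g,n}$. In Section 4 we compute the homology of a complex of diagrams. In Section 5 we map the moduli space to a space built from these diagrams and identify the classes $\epsilon_i$. The results of Sections 2 and 3 are proved in Section 6.

\section{The cohomology ring in the stable range}

Homology and cohomology always have rational coefficients. For an orbifold they agree with those of the underlying space.

\subsection{Real stable curves}
A \emph{real stable curve of type $(g,n,l)$} is a stable complex curve $C$ of genus $g$ with an antiholomorphic involution $\sigma$, with $n$ marked points fixed by $\sigma$ and $l$ further pairs of marked points $(z_j,\sigma z_j)$. These curves form a compact orbifold $X_{g,n,l}$; see \cite{Se,Liu}. We omit $l$ when it is zero, and we omit all the indices when they are clear.

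A node or an irreducible component is \emph{real} if $\sigma$ preserves it. There are three kinds of nodes.
\begin{enumerate}
\item A \emph{crossing} is a real node with real branches. It is smoothed as $xy=t$ with $t\in\RR$.
\item A \emph{solitary node} is a real node with conjugate branches. It is smoothed as $x^2+y^2=t$ with $t\in\RR$.
\item A pair of conjugate nodes has one smoothing parameter $t\in\CC$.
\end{enumerate}
The smoothing parameters are part of a coordinate system on an orbifold chart. An \emph{oval} is a connected component of the real locus $C^\sigma$ that contains no node. A solitary node opens into an oval for $t>0$ and disappears for $t<0$.

\begin{definition}
$Y_{g,n,l}\subset X_{g,n,l}$ is the open set of curves all of whose nodes and irreducible components are real, and $U_{g,n,l}\subset Y_{g,n,l}$ is the open set of irreducible curves. A tilde denotes the $2^n$-fold cover obtained by orienting $C^\sigma$ at each real marked point.
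\end{definition}

If $n\ge1$, the condition on components follows from the condition on nodes.

\begin{example}
$Y_{0,n}=X_{0,n}=M_n$. The space underlying $Y_{1,1}=X_{1,1}$ is a circle. It consists of two arcs, parametrizing curves with one oval and with two ovals. They meet at a curve with a crossing and at a curve with a solitary node.
\end{example}

\subsection{The algebra $A_l$}
Forgetting $\sigma$ maps $X_{g,n,l}$ to $\Mbar_{g,n+2l}(\CC)$. We pull back the classes $\kappa_i$ of \cite{AC}, of degree $2i$, and the cotangent classes $\psi_j$ of the points $z_j$, of degree $2$. Under a gluing map, $\kappa_i$ pulls back to the sum of the classes $\kappa_i$ of the factors \cite{AC}.

Let $\Delta$ be the orbifold of pairs consisting of a curve in $X$ and a solitary node on it. The map $\iota:\Delta\to X$ is a proper immersion of codimension one, cooriented by $t>0$. Let $p\in H^4(\Delta)$ be the square of the first Chern class of the tangent line to either branch of the node. We put
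\[
\epsilon_i=\iota_*(p^i)\in H^{4i+1}(X),\qquad i\ge0 .
\]

\begin{definition}
$A_l$ is the free graded commutative algebra on symbols $\psi_1,\dots,\psi_l$, $\kappa_{2i}$ $(i\ge1)$ and $\epsilon_i$ $(i\ge0)$, with the degrees just given.
\end{definition}

\subsection{The main theorem}

\begin{theorem}\label{main}
If $g\ge n+13k+12$, then the homomorphisms
\[
A_l\longrightarrow H^*(Y_{g,n,l})\longrightarrow H^*(\wt Y_{g,n,l})
\]
are isomorphisms in degree $k$. The same holds with $U$ in place of $Y$ as soon as $g\ge n+4k+12$.
\end{theorem}

The second isomorphism says that the stable cohomology vanishes when it is twisted by the tangent lines at a nonempty set of real marked points.

\subsection{The action of the genus zero operad}
Attaching curves to the first $m$ points of a curve of genus $0$ gives a map
\[
\gamma:M_{m+1}\times Y_{g_1,1}\times\dots\times Y_{g_m,1}\longrightarrow Y_{g,1},\qquad g=g_1+\dots+g_m .
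\]

\begin{corollary}\label{operad}
If $g\ge13k+13$, then in total degree $k$ the map $\gamma_*$ vanishes on $H_j(M_{m+1})\otimes H_*(\prod Y_{g_i,1})$ for every $j>0$.
\end{corollary}

\subsection{Outline of the proofs}
We filter $U$ by the number of crossings. In each stratum, the walls of solitary nodes allow us to remove every oval without a special point. What remains is a union of moduli spaces of surfaces with few boundary circles, so stability applies. The first page of the spectral sequence is then a complex of four-valent diagrams tensored with the classes $\kappa_{2i}$ and $\psi_j$. This complex is a Koszul complex in the Brauer category with loop value $1$. Comparing it with loop value $0$ reduces it to an exterior algebra on polygons with $4i+1$ vertices, which pair nontrivially with the classes $\epsilon_i$. Finally, reducible curves contribute only twisted cohomology, which has already been shown to vanish.

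\section{Results concerning the compact space}

\subsection{The decomposition}
Fix $n$ and $k$, and an integer $N\ge n+4k+12$. Call a node \emph{inner} if it is real and both of its branches lie on the same irreducible component. Call a component \emph{large} if its geometric genus plus the number of inner nodes on it is at least $N$.

Given $C\in X_{g,n}$, cut $C$ at all nodes that lie on a large component and are not inner. The connected pieces are the large components and some other curves, which we call \emph{small}. The \emph{type} $\tau$ of $C$ is the graph with a vertex for each piece and an edge for each cut node. It remembers the genera, the marked points, the involution, and which vertices are large. Let $e(\tau)$ be the number of edges.

To each $\sigma$-orbit $v$ of vertices we attach a compact orbifold $X_v$. It is $X_{g_v,n_v,l_v}$ if the vertex is fixed, and $\Mbar_{g_v,r_v}(\CC)$ otherwise. The branches of the cut nodes count as marked points. Define a graded vector space $H_v$ as follows.
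\begin{enumerate}
\item If $v$ is large and fixed, $H_v=A_{l_v}$.
\item If $v$ is large and not fixed, $H_v=\QQ[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_{r_v}]$.
\item If $v$ is small, $H_v=H^*(X_v,X_v^L)$, where $X_v^L$ is the open set of curves that have a large component.
\end{enumerate}
The gluing map $\xi_\tau:\prod_vX_v\to X_{g,n}$ has a normal bundle of rank $e(\tau)$. If no cut node is a crossing, this bundle is oriented by choosing one node from each conjugate pair. The group $\Aut\tau$ then acts on its orientations through a character $\ori_\tau$.

\begin{theorem}\label{compact}
For every $g$ there is an isomorphism
\[
H^k(X_{g,n})\cong\bigoplus_\tau\Big(\ori_\tau\otimes\bigotimes_vH_v\Big)^{\Aut\tau}_{k-e(\tau)},
\]
where $\tau$ runs over the types in which no cut node is a crossing, and the subscript denotes the degree. Only types whose small vertices all have genus less than $(k+1)N$ contribute.
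\end{theorem}

\subsection{Betti numbers}

\begin{corollary}\label{betti}
Fix $n$.
\begin{enumerate}
\item For each $k$, the Betti number $b_k(X_{g,n})$ agrees with a quasi-polynomial in $g$ for large $g$.
\item For large $g$ we have $b_2(X_{g,n})=0$. Also $b_1(X_{g,n})=1$, except that $b_1(X_{g,0})=2$ for even $g$.
\item $b_4(X_{g,n})\ge\lfloor(g-n-28)/2\rfloor$.
\item For each $h\ge1$ and $j\ge0$, and for large $g$, the group $H^j(\Mbar_{h,1}(\CC))$ embeds in $H^{j+2}(X_{g,n})\oplus H^{j+4}(X_{g,n})$.
\end{enumerate}
\end{corollary}

We have not tried to make the ranges sharp, and we expect the following.

\begin{conjecture}
The bounds on $g$ in Theorem \ref{main} can be chosen independent of $n$.
\end{conjecture}

\section{The complex of diagrams}\label{s:diag}

\subsection{Diagrams}
In this section a \emph{crossing} is a set of four half-edges, divided into two pairs called its branches. A \emph{resolution} of a crossing is a pairing of the half-edges of one branch with those of the other. There are two resolutions.

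Let $S$ be a finite set. A \emph{diagram with legs $S$} is a finite set of crossings, together with a perfect matching of the union of $S$ and all the half-edges. Resolving a crossing gives a new diagram, provided that we erase any closed circle on which no crossing remains. To a diagram $D$ we attach the cube $I_D=\prod_vI_v$. Here $v$ runs over the crossings, and $I_v$ is an interval whose ends are labelled by the two resolutions of $v$.

Let $\cC_j(S)$ be spanned by diagrams $D$ with $j$ crossings and an orientation of $I_D$. Diagrams are taken up to isomorphism fixing $S$, and reversing the orientation changes the sign. The boundary of the cube makes $\cC(S)$ a chain complex. The complex $\cC=\cC(\emptyset)$ is a graded commutative dg algebra under disjoint union. A perfect matching of $S\sqcup S'$ defines a chain map $\cC(S)\to\cC(S')$ by attaching strands to the legs.

\begin{theorem}\label{diag}
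\begin{enumerate}
\item If $|S|$ and $|S'|$ are even, all matchings induce the same map $H(\cC(S))\to H(\cC(S'))$, and this map is an isomorphism.
\item $H(\cC)$ is an exterior algebra with one generator in each degree $4i+1$, $i\ge0$.
\end{enumerate}
\end{theorem}

\subsection{Koszul complexes}
For $\nu\in\QQ$ let $\Br_\nu$ be the additive Karoubian envelope of the Brauer category over $\QQ$ with loop value $\nu$ \cite{De}. It is a symmetric monoidal category generated by an object $V_\nu$ with a nondegenerate symmetric pairing. Perfect matchings form a basis of the morphisms between tensor powers of $V_\nu$, and a closed loop is equal to $\nu$.

Let $P$ be an object with a nondegenerate symmetric pairing $\mathrm{ev}:S^2P\to\one$. Write $K(P)$ for the Koszul complex of $\mathrm{ev}$. It is the exterior algebra $\bigoplus_j\Lambda^j(S^2P)$, with the derivation that extends $\mathrm{ev}$.

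\begin{lemma}\label{koszul}
If $Q$ is a direct summand of an object of the form $P\otimes Q'$, then $Q\otimes K(P)$ is contractible.
\end{lemma}

\begin{proof}
It is enough to treat $Q=P$. Let $a:P\to P\otimes S^2P$ be $\mathrm{coev}\otimes1$ followed by projection of the last two factors to $S^2P$. Then $(1\otimes\mathrm{ev})a=1$. Let $h$ be the endomorphism of $P\otimes K(P)$ that applies $a$ and multiplies the new factor $S^2P$ into $K(P)$. Since $d$ is a derivation, $dh+hd=1$.
\end{proof}

The pairing on $\Lambda^2V_1$ is
\[
\langle a\wedge b,\,c\wedge d\rangle=\langle a,c\rangle\langle b,d\rangle-\langle a,d\rangle\langle b,c\rangle,
\]
which is the difference of the two resolutions of a crossing. Reversing one branch of a crossing $v$ reverses $I_v$, while exchanging the two branches fixes $I_v$. Hence
\[
\cC(S)=\Hom\big(V_1^{\otimes S},K(\Lambda^2V_1)\big).
\]

\begin{proof}[Proof of Theorem \ref{diag}(1)]
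Any two matchings of $S\sqcup S'$ are related by a sequence of transpositions of endpoints. So their difference is a sum of morphisms that factor through objects $\Lambda^2V_1\otimes V_1^{\otimes r}$. These objects are self-dual, so by Lemma \ref{koszul} such morphisms induce zero on homology. Since loops have value $1$, a composite of matchings is a matching. The maps in the two directions are therefore inverse to each other.
\end{proof}

\subsection{Loose ends and beads}
We now enlarge the class of diagrams without legs in two ways. We allow half-edges to be unmatched, or \emph{loose}. We also allow a second kind of vertex, a \emph{bead}, which has two half-edges. The two resolutions of a bead are to join its half-edges and to cut them apart, leaving two loose ends. Circles and segments without vertices are erased. Let $\cC^+$ be the resulting dg algebra, and let $\cC'\subset\cC^+$ be spanned by the diagrams without beads.

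Put $V=\one\oplus V_0\in\Br_0$, and read a loose end as the inclusion $\one\to V$. Then circles and segments both have value $1$. The coevaluation of $V$ is that of $V_0$ plus a pair of loose ends. So partial matchings are related to the obvious basis of $\Hom(\one,V^{\otimes r})$ by a unitriangular matrix, and they also form a basis. It follows that
\[
\cC'=\Hom\big(\one,K(\Lambda^2V)\big),\qquad
\cC^+=\Hom\big(\one,K(\Lambda^2V)\otimes\Lambda^\bullet(S^2V)\big).
\]
The differential on the last factor is ``join minus cut'', which is the pairing of $V_0$ extended by zero. Thus $\cC^+$ contains the dg subalgebras
\[
\mathcal D=\Hom\big(\one,K(\Lambda^2V)\otimes K(V_0)\big),\qquad
\mathcal K=\Hom\big(\one,K(V_0)\big).
\]

\begin{proposition}\label{zigzag}
The inclusions $\cC\subset\cC'\subset\mathcal D\supset\mathcal K$ are quasi-isomorphisms. The algebra $\mathcal K$ has zero differential, and it is the exterior algebra on elements $w_i$ of degree $4i+1$, $i\ge0$. In $\cC^+$, the element $w_i$ is a circle with $4i+1$ beads plus a linear combination of disjoint unions of paths.
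\end{proposition}

This proves Theorem \ref{diag}(2).

\begin{proof}
Let $\widehat\cC=\bigoplus_{r\ge0}\cC(\{1,\dots,r\})_{S_r}$. This complex differs from $\cC'$ only in that segments without vertices are not erased. If $s$ denotes the operation of adding such a segment, we have an exact sequence
\[
0\longrightarrow\widehat\cC\xrightarrow{\ s-1\ }\widehat\cC\longrightarrow\cC'\longrightarrow0 .
\]
The summands with odd $r$ vanish, and Theorem \ref{diag}(1) gives $H(\widehat\cC)=H(\cC)\otimes\QQ[s]$. Hence $\cC\subset\cC'$ is a quasi-isomorphism.

Next, $\Lambda^2V=V_0\oplus\Lambda^2V_0$. So $V_0$ is a summand of $\Lambda^2V$, and $\Lambda^2V$ is a summand of $V_0\otimes V$. Filter $\mathcal D/\cC'$ by the degree in $K(V_0)$. The graded pieces are
\[
\Hom\big(\one,K(\Lambda^2V)\otimes\Lambda^j(S^2V_0)\big),\qquad j\ge1,
\]
and they are acyclic by Lemma \ref{koszul}. The same argument, with the two factors exchanged, shows that $\mathcal D/\mathcal K$ is acyclic.

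Finally, $\mathcal K$ is spanned by disjoint unions of polygons with edges labelled by $V_0$. An automorphism acts by the sign of the permutation of the vertices. A rotation of an $m$-gon has sign $(-1)^{m-1}$, and for odd $m$ a reflection has sign $(-1)^{(m-1)/2}$. So the $m$-gon is nonzero exactly when $m\equiv1\pmod4$, and $\mathcal K$ is the exterior algebra on these polygons. The differential of the $m$-gon is a multiple of the $(m-1)$-gon if $m>1$, and is $\dim V_0=0$ if $m=1$. Hence it vanishes. An edge labelled by $V_0$ is an ordinary edge minus a pair of loose ends, which gives the last statement.
\end{proof}

\subsection{Directed diagrams}
Suppose that $S$ is divided into sources and sinks. A diagram with legs $S$ is \emph{directed} if its edges are directed compatibly with $S$, so that each branch of each crossing has one incoming and one outgoing half-edge. Then exactly one resolution of each crossing respects the directions.

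Let $\cC^{\rm dir}(S)$ be spanned by directed diagrams with an ordering of the crossings, where a reordering acts by its sign. The differential is the alternating sum of the directed resolutions. This time a term is set equal to \emph{zero} if it creates a closed circle without crossings.

\begin{lemma}\label{directed}
If $S$ contains a source, then $\cC^{\rm dir}(S)$ is acyclic.
\end{lemma}

\begin{proof}
Define $h(D)$ by adding a crossing on the edge that leaves a fixed source, and putting it first in the ordering. One branch of the new crossing lies along this edge, and the two half-edges of the other branch are matched with each other. Its directed resolution gives back $D$ and creates no circle. The new crossing is adjacent to a leg, so it has no effect on whether another resolution creates a circle without crossings. Hence $dh+hd=1$.
\end{proof}

\section{The real locus of a curve as a diagram}\label{s:W}

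\subsection{The space $W$}
Identify each $I_v$ with $[-1,1]$, with coordinate $t_v$. Glue the cubes $I_D$ of all the diagrams in $\cC^+$ along isomorphisms, and identify each face with the cube of the corresponding resolved diagram. Call the result $W^+$. Let $W\subset W^+$ be the subcomplex of diagrams without beads or loose ends.

Both spaces are connected commutative monoids under disjoint union. They have finitely many cells in each dimension, and each open cell is the quotient of an open cube by a finite group. Therefore $H_*(W)=H(\cC)$ and $H_*(W^+)=H(\cC^+)$.

Let $W_j\subset W$ be the open set where at most $j$ coordinates vanish. It deformation retracts onto the $j$-skeleton: multiply all coordinates by a growing factor and truncate them at $\pm1$. So $H_*(W_j,W_{j-1})$ is $\cC_j$, concentrated in degree $j$.

\subsection{Polygons}
Let $B$ be the orbispace of metric polygons of perimeter $1$, up to rotation and reflection, in which a side of length $0$ is deleted. By \cite[\S2.2]{Ko}, its oriented double cover is rationally equivalent to $BSO(2)$ by means of the tautological circle bundle. Hence $H^*(B)=\QQ[p]$, where $p$ is the Pontryagin class of that bundle. The $m$-gons form an open $(m-1)$-simplex modulo the dihedral group. So $H_{4i}(B)$ is spanned by the cell of $(4i+1)$-gons, and $p^i$ is nonzero on this cell.

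Let $\Omega$ be $B\times[0,\infty]$ with both ends collapsed to a single base point. Let $\theta$ be the generator of $H^1_c((0,\infty))$. Represent the class $\theta\times p^i$ by a pointed map $u_i$ from $\Omega$ to a topological abelian group $K(\QQ,4i+1)$.

Consider a point $x\in I_D$. Resolve each vertex with $t_v\ne0$ according to the nearer end of $I_v$. Let $c$ be one of the resulting closed circles that avoid the unresolved vertices. Each time $c$ passes a former vertex $v$, record a side of length $-\log|t_v|$. This gives a polygon of some perimeter $w(c)$, and hence a point $f(c)\in\Omega$, which is the base point if $w(c)=0$. Define
\[
W^+\longrightarrow K(\QQ,4i+1),\qquad x\longmapsto\sum_cu_i(f(c)).
\]
This map is continuous. Indeed, as $t_v\to0$ the circles passing $v$ have perimeter tending to $\infty$, and as $|t_v|\to1$ the corresponding sides disappear. It is also a homomorphism of monoids. So it defines a primitive class $e_i\in H^{4i+1}(W^+)$.

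\begin{proposition}\label{HW}
$H^*(W)$ is the exterior algebra on the restrictions of the classes $e_i$, $i\ge0$.
\end{proposition}

\begin{proof}
We evaluate $e_i$ on the cycle $w_i$ of Proposition \ref{zigzag}. On the cube of a union of paths, the map above is constant. On the cube of the circle with $4i+1$ beads, it is constant outside the orthant where every bead is joined. On that orthant, $f$ is the suspension of the characteristic map of the cell of $(4i+1)$-gons. Hence $\langle e_i,w_i\rangle\ne0$.

By Proposition \ref{zigzag}, $w_i$ is homologous in $W^+$ to a cycle in $W$. So $e_i$ restricts to a nonzero primitive class on $W$. In a connected Hopf algebra over $\QQ$, nonzero primitive elements of distinct odd degrees generate an exterior algebra. By Theorem \ref{diag}(2), this subalgebra has the same Poincar\'e series as $H^*(W)$.
\end{proof}

\subsection{The map $\rho$}
By the collar lemma \cite{Bu}, there is $\delta>0$ such that distinct simple closed geodesics of length at most $\delta$ on a complete hyperbolic surface are disjoint. Let $C\in X$, and give the complement of the nodes and marked points its hyperbolic metric. Then $\sigma$ is an isometry.

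Suppose that a simple closed geodesic $\gamma$ of length less than $\delta$ meets $C^\sigma$. Then it meets $\sigma\gamma$, so $\sigma\gamma=\gamma$. Either $\gamma$ is an oval, or it crosses $C^\sigma$ at exactly two points. In the second case we call $\gamma$ a \emph{neck}.

Pinching the necks turns them into crossings. Let $D$ be the real locus of the pinched curve, regarded as a diagram by forgetting marked points, ovals and solitary nodes. Define $\rho(C)\in I_D$ as follows. If $v$ is a crossing of $C$, put $t_v=0$. If $v$ comes from a neck of length $\ell$, put $|t_v|=\ell/\delta$, on the side of the resolution realized by $C^\sigma$.

Lengths of geodesics vary continuously in families of stable curves. The geodesic that shrinks to a node is a neck exactly when the node is a crossing. So we obtain a continuous map
\[
\rho:X_{g,n,l}\longrightarrow W,
\]
and $\rho^{-1}(W_j)$ is the set of curves with at most $j$ crossings.

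\begin{proposition}\label{epsilon}
$\rho^*e_i=\pm\epsilon_i$.
\end{proposition}

\begin{proof}
Let $O$ be the orbifold of pairs $(C,c)$, where $c$ is an oval of $C$. The projection $\pi:O\to X$ is a local diffeomorphism. Allowing $c$ to be a solitary node gives an orbifold $\overline O$ with boundary $\Delta$. The ovals form a circle bundle over $O$. Its Pontryagin class extends to a class $p$ on $\overline O$ which agrees with the earlier class $p$ on $\Delta$. This is because the small oval $x^2+y^2=t$ is a circle in the tangent line to a branch, which has coordinate $x+iy$.

The circles that occur in the definition of $e_i$ at $\rho(C)$ are the ovals of $C$ that meet a neck. The other ovals have $w(c)=0$ and contribute nothing. The perimeter $w$ is a continuous function $\overline O\to[0,\infty)$. It vanishes near $\Delta$, since a short geodesic oval meets no neck.

The function $w$ is also proper. To see this, let $C_m\to C$ in the compact space $X$, and let $c_m$ be an oval of $C_m$. After passing to a subsequence, either $c_m$ converges to an oval or a solitary node of $C$, or $c_m$ passes through a neck that shrinks to a crossing of $C$. In the latter case $w(c_m)\to\infty$.

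Where $w>0$, the polygon of $c$ is obtained from $c$ by collapsing the arcs outside the necks. So the two circle bundles are fibre homotopy equivalent, and they have the same Pontryagin class. Summation over $c$ is the trace map $\pi_!:H^*_c(O)\to H^*(X)$. Therefore
\[
\rho^*e_i=\pi_!\big(w^*\theta\cup p^i\big).
\]
Now $\theta$ is the coboundary of $1\in H^0(\{0\})$. By naturality, $w^*\theta\cup p^i$ is, up to sign, the image of $p^i$ under the coboundary map $\partial:H^*(\Delta)\to H^{*+1}_c(O)$. A collar of $\Delta$ in $\overline O$ identifies $\pi_!\partial$ with $\iota_*$.
\end{proof}

\section{The proof of the main results}

\subsection{Mapping class groups}
Let $\Sigma$ be a compact connected surface with $b\ge0$ boundary circles and $l$ interior marked points, each with a local orientation. Put $h(\Sigma)=2-b-\chi(\Sigma)$. Let $\Mod(\Sigma)$ be the mapping class group that fixes the boundary pointwise, the marked points with their local orientations, and the orientation of $\Sigma$ if there is one. Let $\psi_j$ be the Euler classes at the marked points. We use the following known result, in a range weaker than the best available.

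\begin{theorem}\label{stab}
In degrees $q$ with $4q+5\le h(\Sigma)$, the algebra $H^*(\Mod(\Sigma))$ is the polynomial algebra on $\psi_1,\dots,\psi_l$ and the following classes.
\begin{enumerate}
\item If $\Sigma$ is orientable, the Miller--Morita--Mumford classes, of degrees $2,4,6,\dots$.
\item If $\Sigma$ is not orientable, the even Miller--Morita--Mumford classes of the orientation double cover, of degrees $4,8,12,\dots$.
\end{enumerate}
\end{theorem}

For $l=0$, part (1) is due to Harer, Ivanov, Madsen and Weiss \cite{Ha,Iv,MW}. Part (2) is due to Wahl \cite{Wa}, using \cite{GMTW}; see \cite{ERW} for this form of the generators. For $l>0$, apply the Leray--Hirsch theorem to the fibration $B\Mod(\Sigma)\to BSO(2)^l$, whose fibre is obtained by replacing the marked points by boundary circles; compare \cite{Lo}.

\subsection{Curves without crossings}
For $C\in U$, let $\Sigma(C)$ be the quotient of the normalization of $C$ by $\sigma$. This is a compact connected surface, whose boundary is the real locus of the normalization. We use the superscript $\no$ for the set of curves with $\Sigma(C)$ non-orientable. This set is open.

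Let $Z_{g,n,l}\subset\wt U_{g,n,l}$ be the open set of curves without crossings. Let $Z^0\subset Z$ consist of the smooth curves that have a marked point on every oval.

\begin{lemma}\label{retract}
The inclusion $Z^{0,\no}\subset Z^{\no}$ is an isomorphism on homology. If $n\ge1$, so is the inclusion $Z^0\subset Z$.
\end{lemma}

\begin{proof}
We treat $Z$; the argument for $Z^\no$ is the same. Let $Z^m$ be the set of curves for which the number of unmarked ovals plus the number of solitary nodes is $m$. Near a curve in $Z^m$, this number is $m$ minus the number of negative smoothing parameters. So $Z^{\le m}$ is open, and $Z^m$ is a closed subset of it, given locally by the inequalities $t_i\ge0$. By excision,
\[
H_*(Z^{\le m},Z^{\le m-1})=H_*(Z^m,\partial Z^m).
\]

Each component of $Z^m$ is the quotient by a mapping class group of the Teichm\"uller space $\mathcal T$ of a surface $\Sigma$, in which the $m$ unmarked boundary circles may have length zero. All points of $\mathcal T$ give irreducible curves, because $\Sigma$ has a marked boundary circle or is non-orientable. Fenchel--Nielsen coordinates \cite{Se,Liu} give $\mathcal T\cong[0,\infty)^m\times\RR^r$. For $m\ge1$ both $\mathcal T$ and $\partial\mathcal T$ are contractible. So the equivariant homology of this pair vanishes, and so does $H_*(Z^m,\partial Z^m)$.
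\end{proof}

Each component of $Z^0$ is a classifying orbifold for a group $\Mod(\Sigma)$. Indeed, fixing an oriented point on every boundary circle is homotopically the same as fixing the boundary.

\subsection{Irreducible curves}

\begin{proposition}\label{irr}
If $g\ge n+4k+12$, then $A_l\to H^*(\wt U_{g,n,l})$ is an isomorphism in degree $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the spectral sequence.} Filter $\wt U$ by the open sets of curves with at most $j$ crossings. The curves with exactly $j$ crossings form a suborbifold of codimension $j$. Number the crossings, and order and orient their branches. This gives a Galois cover with a group $G_j$ of order $8^jj!$, and normalizing the crossings identifies the cover with $Z_{g-j,n+2j,l}$. On the cover, the signs of the smoothing parameters orient the normal bundle. Let $\ori$ be the character by which $G_j$ acts on this orientation. The Thom isomorphism gives a spectral sequence
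\[
E^1_{j,q}=\big(H_q(Z_{g-j,n+2j,l})\otimes\ori\big)_{G_j}\ \Longrightarrow\ H_{j+q}(\wt U).
\]
The differential $d^1$ is the boundary of the cube of smoothing parameters. That is, it is the alternating sum, over the crossings, of the difference of the two smoothings. There are similar spectral sequences for $\wt U^\no$ and for the pair $(\wt U,\wt U^\no)$. By Lemma \ref{retract} we may replace $Z$ by $Z^0$ in the former, and also in the latter if $n\ge1$.

Two half-arcs of the real locus leave each real marked point, and the orientation distinguishes them. Let $S$ be the set of half-arcs at the $n$ original marked points. The real locus of a curve in $Z^0_{g-j,n+2j,l}$ matches all the half-arcs in pairs. So it defines a diagram with legs $S$ and $j$ crossings. The surface $\Sigma$ has $b\le n+2j$ boundary circles, and
\[
h(\Sigma)=g-j+1-b\ge g+1-n-3j .
\]
Hence Theorem \ref{stab} applies to every term with $j+q\le d$ as soon as
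\begin{equation}\label{range}
g\ge n+4d+4 .
\end{equation}

\emph{Step 2: the non-orientable part.} Let $R\subset A_l$ be the polynomial algebra on the $\kappa_{2i}$ and $\psi_j$. Assume \eqref{range} and $j+q\le d$. By the classification of surfaces, each matching of the half-arcs comes from exactly one component of $Z^{0,\no}$.

Cutting a curve of this component along its real locus gives the orientation double cover of $\Sigma$. The family is trivial near the real locus. So $\kappa_{2i}$ is the corresponding class of Theorem \ref{stab}(2), up to sign and a polynomial in the $\psi_j$. Thus the cohomology of the component in degree $q$ is $R_q$.

The classes in $R$ are defined on all of $\wt U$ and are compatible with gluing. So they are preserved by $G_j$ and by the smoothing maps. If a smoothing creates an unmarked oval, we can shrink this oval and make it disappear without leaving the connected component of $Z^\no$. This is the rule of erasing circles in $\cC(S)$. Therefore, in this range,
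\[
E^1_{j,q}(\wt U^\no)=\cC_j(S)\otimes R_q^*,\qquad d^1=d\otimes1 .
\]

The map $\rho$ respects the filtrations, and the spectral sequence of $W$ has only the row $\cC$. Capping with elements of $R$ and then applying $\rho_*$ gives a map from our spectral sequence to that of $W$ tensored with $R^*$. The map $\rho$ preserves the signs of the smoothing parameters, so it has degree one on a small cube transverse to a stratum. Hence on $E^1$ our map is induced by the matching $\cC(S)\to\cC$ that joins the two half-arcs at each marked point.

Take $d=k+2$, so that \eqref{range} is our hypothesis. By Theorem \ref{diag}(1), we get an isomorphism on $E^2$ in total degrees at most $k+1$. So we get an isomorphism of the limits in degree $k$. Dually,
\[
H^*(W)\otimes R\longrightarrow H^*(\wt U^\no),\qquad a\otimes r\longmapsto\rho^*a\cup r,
\]
is an isomorphism in degree $k$. By Propositions \ref{HW} and \ref{epsilon}, this says that $A_l\to H^*(\wt U^\no)$ is an isomorphism in degree $k$.

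This map factors through $H^*(\wt U)$. So it remains to prove that $H_k(\wt U,\wt U^\no)=0$.

\emph{Step 3: the orientable part for $n\ge1$.} We show that $H_k(\wt U,\wt U^\no)=0$ if $g\ge n+4k+8$. Now $E^1$ is a sum over the components of $Z^0$ with $\Sigma$ orientable. Orient $\Sigma$ by the orientation at the first marked point. This picks out one half of the curve and directs the boundary of $\Sigma$, so the diagram becomes directed.

A component is determined by its matching, the directions of the circles, and the half in which each $z_j$ lies. The only constraint is that $g-j+1-b$ be even. A directed resolution changes $b$ by $\pm1$, so this constraint selects a direct summand of $\cC^{\rm dir}(S)$.

Smoothing a crossing attaches a band to $\Sigma$. The smoothing that violates the directions gives a non-orientable surface, and contributes zero to the relative differential. If the directed smoothing creates an unmarked oval, then making this oval disappear replaces it by a cross-cap, so again the contribution is zero. Otherwise we obtain the usual map between mapping class groups of oriented surfaces. It preserves the generators of Theorem \ref{stab}(1), since the bundles are trivial near the boundary.

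Thus, in total degrees at most $k+1$, each row of $E^1$ is a direct sum of direct summands of complexes $\cC^{\rm dir}(S)$. By Lemma \ref{directed}, $E^2$ vanishes in total degree $k$.

\emph{Step 4: the orientable part for $n=0$.} Let $U'\subset U_{g,0,l}$ be the open set of curves that have a smooth real point. If $\Sigma(C)$ is orientable then it has boundary, because the normalization of $C$ is connected. So $U'$ contains the closed set $U\smallsetminus U^\no$, and
\[
H_*(U,U^\no)=H_*(U',U'\cap U^\no).
\]

The spaces $\wt U_{g,m+1,l}$, $m\ge0$, form a semi-simplicial orbifold over $U'$. An $m$-simplex is a tuple of $m+1$ distinct oriented smooth real points. This is a topological flag complex. Its vertex space surjects onto $U'$ and has local sections through every point. Any finite set of vertices in a fibre has a common neighbour in that fibre. By \cite[Theorem 6.2]{GRW}, applied to classifying spaces, these properties imply that its realization is weakly equivalent to $U'$. The same holds over $U'\cap U^\no$.

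So there is a spectral sequence from the groups $H_q(\wt U_{g,m+1,l},\wt U^\no_{g,m+1,l})$ converging to $H_{m+q}(U,U^\no)$. By Step 3, these groups vanish for $m+q=k$ when $g\ge4k+9$.
\end{proof}

The map of Proposition \ref{irr} factors through $H^*(U)$, which injects into $H^*(\wt U)$. This proves Theorem \ref{main} for $U$. In particular:
\begin{equation}\label{flip}
\begin{minipage}{0.85\textwidth}
if $g\ge n+4j+12$, then reversing the orientation at a real marked point acts trivially on $H^j(\wt U_{g,n,l})$.
\end{minipage}
\end{equation}

\subsection{Reducible curves}

\begin{proof}[Proof of Theorem \ref{main} for $Y$]
All our classes are defined on $Y$. So by Proposition \ref{irr} it is enough to show that $H^k(\wt Y,\wt U)=0$.

Filter $\wt Y$ by the number of irreducible components. Consider a stratum of curves with $r\ge2$ components, joined to each other by $e$ nodes. These nodes are crossings, because all components are real. The stratum has codimension $e$, and it has a finite Galois cover $\prod_v\wt U_{g_v,n_v,l_v}$, where
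\[
\sum_vg_v=g-(e-r+1),\qquad\sum_vn_v=n+2e,\qquad r\le e+1 .
\]
Reversing the orientation of one branch of one of the $e$ nodes reverses the orientation of the normal bundle. So the contribution of the stratum to $H^k(\wt Y,\wt U)$ lies in the part of $H^{k-e}(\prod_v\wt U_{g_v,n_v,l_v})$ on which all these reversals act by $-1$.

Every component carries at least one such branch. Suppose that the contribution is nonzero. By the K\"unneth formula and \eqref{flip}, there are degrees $j_v$ with sum $k-e$ such that $g_v\le n_v+4j_v+11$ for every $v$. Adding these inequalities gives
\[
g\le n+4k-e+10r+1\le n+4k+9e+11\le n+13k+11,
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{operad}]
The map $\gamma$ is transverse to $\iota$, and every solitary node of a glued curve lies on one of the pieces. So $\gamma^*\epsilon_i$, like $\gamma^*\kappa_{2i}$, is the sum of the corresponding classes of the factors.

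On $M_{m+1}$ we have $\epsilon_i=0$, since there are no solitary nodes. We also have $\kappa_{2i}=0$. Indeed, the cohomology of $\Mbar_{0,m+1}(\CC)$ is generated by classes of real divisors \cite{Ke}. Conjugation negates these classes, so they vanish rationally on the real locus.

By Theorem \ref{main}, in degree $k$ the image of $\gamma^*$ therefore lies in $H^0(M_{m+1})\otimes H^*(\prod Y_{g_i,1})$. This is the dual of the assertion.
\end{proof}

\subsection{The compact space}

\begin{proof}[Proof of Theorem \ref{compact}]
For $C\in X$, let $a(C)$ be the total degree of the log canonical bundle on the large components of $C$, and let $e(C)$ be the number of cut nodes. Order the pairs $I(C)=(a(C),-e(C))$ lexicographically.

Let $C'$ be a small deformation of $C$. An inner node of $C$ either stays inner or is smoothed, and in the latter case it adds to the geometric genus. So each large component of $C$ becomes part of a large component of $C'$, and $a(C')\ge a(C)$. If equality holds, then every cut node of $C'$ comes from a cut node of $C$. Thus $I(C')\ge I(C)$. Equality holds exactly when no cut node is smoothed and no small piece acquires a large component. In particular, the sets $X_{\ge I}$ form an open filtration of $X$.

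For a large vertex $v$, let $X_v^\circ\subset X_v$ be $U_{g_v,n_v,l_v}$ if $v$ is fixed, and the locus of smooth curves otherwise. The local description just given and the Thom isomorphism show that $H^d(X_{\ge I},X_{>I})$ is the sum, over the types $\tau$ with invariant $I$, of the groups
\begin{equation}\label{E1}
H^{d-e(\tau)}\Big(\prod_{v\text{ large}}X^\circ_v\times\prod_{v\text{ small}}(X_v,X^L_v)\Big)^{\Aut\tau},
\end{equation}
with coefficients twisted by the orientations of the normal bundle of $\xi_\tau$.

Let $d\le k$. A large fixed vertex has $g_v\ge N$ and $n_v\le n+e(\tau)$. So Proposition \ref{irr} applies to it in all degrees up to $k-e(\tau)$. Theorem \ref{stab}(1) applies to the other large vertices in these degrees.

Suppose that some cut node is a crossing. Then one of its branches lies on a large fixed vertex. The coefficients on that factor are twisted by the tangent line at this branch, so \eqref{E1} vanishes by \eqref{flip}. For the remaining types, \eqref{E1} is the summand described in the theorem.

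It remains to show that every element $\alpha$ of \eqref{E1} with $d\le k$ lifts to $H^d(X,X_{>I})$. Then the spectral sequence of the filtration degenerates in degree $k$.

For large $v$, the classes in $H_v$ are defined on the compact space $X_v$. So $\alpha$ extends to a class $\bar\alpha$ on $\prod_vX_v$ with support in the closed set $F$ where no small piece has a large component. We have $I\circ\xi_\tau\le I$ on $F$. Equality holds only when every large vertex lies in $X_v^\circ$, since otherwise $a$ drops or there is an extra cut node. Hence $\xi_{\tau*}\bar\alpha$ is a class in $H^d(X,X_{>I})$, and it restricts to $|\Aut\tau|\,\alpha$.

For the last statement, note that a curve with at most $k$ nodes has at most $k+1$ components. If none of them is large, its genus is at most $(k+1)(N-1)+k$. So if $g_v\ge(k+1)N$, the complement of $X_v^L$ has codimension greater than $k$. Then $H_v$ vanishes in degrees at most $k$.
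\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
(1) A contributing type has at most $k$ edges, and its small vertices have bounded genus. So if we forget the genera of the large vertices, only finitely many shapes remain.

Fix a shape, with automorphism group $\Gamma$. The representation of $\Gamma$ on the degree $k-e(\tau)$ part of $\ori_\tau\otimes\bigotimes_vH_v$ does not depend on the forgotten genera. The total contribution of the shape is the average, over $\gamma\in\Gamma$, of the trace of $\gamma$ times the number of $\gamma$-invariant choices of these genera. This number counts the solutions in integers $x_i\ge N$ of an equation $\sum c_ix_i=g-c_0$, with fixed integers $c_i$ that are positive for $i\ne0$. Hence it is eventually a quasi-polynomial in $g$.

(2) Let $g$ be large and $k\le2$. The type with one large vertex and no edges contributes the degree $k$ part of $A_0$. This is spanned by $\epsilon_0$ for $k=1$ and is zero for $k=2$.

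If a solitary node is cut, it joins two conjugate large components. With at most two edges, these components make up the whole curve, so $n=0$. One such node occurs exactly when $g$ is even. Its smoothing is canonically cooriented, so it contributes $\QQ$ to $H^1$, and it contributes nothing to $H^2$. If there are two such nodes, exchanging them acts by $-1$ on $\ori_\tau$, so there is no contribution to $H^2$.

There remain the types with one conjugate pair of cut nodes. They can contribute only for $k=2$, through classes of degree $0$. The involution $\sigma$ is an automorphism of $\tau$ and acts on $\ori_\tau$ by $-1$. So it is enough to show that it acts trivially on $H^0(X_v)$ for small $v$. This is clear if $X_v$ is a complex moduli space. Otherwise $X_v=X_{h,m,1}$, and $\sigma$ exchanges $z_1$ and $\sigma z_1$. On a smooth curve, move $z_1$ to $\sigma z_1$ along a path that avoids the real marked points and is transverse to the real locus. Where the path meets the real locus, the stable limits from the two sides agree. So we get a path in $X_{h,m,1}$, and $\sigma$ preserves each connected component.

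(3) Consider the type with a large fixed vertex of genus $g-2h$, joined by one pair of conjugate nodes to two conjugate curves of genus $h\ge1$. Its automorphism group is $\{1,\sigma\}$. The element $\sigma$ negates both $\ori_\tau$ and the class $\psi_1$ on the fixed vertex. So $\psi_1$ contributes a class in degree $4$, whether the two tails are large or small. Take $N=n+28$, and let $h$ run from $1$ to $\lfloor(g-N)/2\rfloor$.

(4) Use the same type with $N>h$ and $N\ge n+4(j+4)+12$. Then the tails are small and $H_v=H^*(\Mbar_{h,1}(\CC))$, on which $\sigma$ acts by conjugation. The anti-invariant classes of degree $j$ contribute to $H^{j+2}$. The invariant classes of degree $j$, multiplied by $\psi_1$, contribute to $H^{j+4}$.
\end{proof}

\end{document}
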